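\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{setting}[theorem]{Setting}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\Move}{\mathsf{Move}}
\newcommand{\Res}{\mathsf{Res}}
\newcommand{\Cor}{\mathsf{Cor}}
\newcommand{\Dbl}{\mathsf{Double}}
\newcommand{\Expo}{\mathsf{Exp}}
\newcommand{\Logo}{\mathsf{Log}}
\newcommand{\fQ}{\mathfrak{Q}}

\begin{document}

\title{Nonlinear Monte Carlo attacks on\\ coin-flipping protocols with\\ inverse-polynomial security}
\author{Claude}
\date{Autonomous unpublished manuscript}
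\maketitle

\begin{abstract}
Flipping a coin between two parties who distrust each other is a basic task of cryptography. One-way functions suffice for it. Berman, Haitner, and Tentes proved that they are also necessary if each cheating party is guaranteed to lose with a constant probability $\varepsilon>0$. The running time of their attack is exponential in $1/\varepsilon$, and for inverse-polynomial $\varepsilon$ the implication was known only for a constant number of messages. In this article we express an attack on a protocol with $K$ messages through a $K$-fold nested expectation, and we carry it out with a recursive sampling scheme of multilevel Picard type. Given a sampler for honest messages, one of the parties then wins with probability $1-2^{-\ell}$ at cost $(2+K/\ell)^{O(\ell)}$. It follows that weak coin flipping with any inverse-polynomial $\varepsilon$ implies one-way functions if the protocol has $O(\log n)$ messages and resists polynomial time, or if it has any number of messages and resists time $n^{O(\log n)}$. We also prove the matching lower bound $(2+K/\ell)^{\Omega(\ell)}$ for all attacks based on such a sampler. The remaining case, polynomial-time security with more than logarithmically many messages, therefore cannot be decided by attacks of this kind.
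\end{abstract}

\newpage
\tableofcontents

\section{Introduction}
\label{sec:intro}

Determining which cryptographic tasks require one-way functions is a central problem in the foundations of cryptography. They are required, for example, for private-key encryption, identification, and bit commitment (see \cite{IL}). For coin flipping, introduced by Blum \cite{Blum}, the picture is incomplete. In a \emph{weak coin-flipping protocol} two parties $\sA$ and $\sB$ agree on a random sign, where $\sA$ prefers $1$ and $\sB$ prefers $-1$. We call the protocol \emph{$\varepsilon$-secure} against a class of attackers if every attacker in the class fails to obtain its preferred outcome with probability at least $\varepsilon$, for all large values of the security parameter $n$. In the usual terminology the bias is then at most $\frac12-\varepsilon$. One-way functions yield protocols with negligible bias (see \cite{Blum,HILL,Naor}).

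In the converse direction, Impagliazzo and Luby \cite{IL} derived one-way functions from protocols with negligible bias. Maji, Prabhakaran, and Sahai \cite{MPS} did so for every inverse-polynomial $\varepsilon$, provided that the number of messages is constant. Haitner and Omri \cite{HO} allowed any number of messages, for strong coin flipping with bias below $(\sqrt2-1)/2$. Berman, Haitner, and Tentes \cite{BHT} covered weak coin flipping with any number of messages and every constant $\varepsilon>0$. Their attack is a recursion of depth $\widetilde O(1/\varepsilon)$, and its running time is exponential in this depth. They left open whether every protocol with inverse-polynomial $\varepsilon$ implies one-way functions. To the best of our knowledge, \cite{MPS} and \cite{BHT} are the strongest previous results on this question.

We approach the question with a method from numerical analysis. Multilevel Picard (MLP) approximations were developed in \cite{EHJK,HJKNW} for semilinear partial differential equations. Beck, Jentzen, and Kruse \cite{BJK} showed that they can evaluate certain $K$-fold nested expectations without a cost exponential in $K$. We show that a nearly perfect attack is governed by one particular nested expectation, and we adapt their method to it. The main results are Theorem~\ref{thm:complexity} and Theorem~\ref{thm:owf} in Section~\ref{sec:complexity}. The following special case indicates their scope.

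\begin{theorem}\label{thm:intro}
Let $c\in\N$, let $\sA$ and $\sB$ be probabilistic polynomial-time interactive algorithms which, on the common input $1^n$, exchange $K(n)$ messages and then output the same element of $\{-1,1\}$, and assume that one-way functions do not exist. Then there exist probabilistic interactive algorithms $\sA^*$ and $\sB^*$ such that
\begin{enumerate}[(i)]
\item for infinitely many $n$ it holds that
\[
\max\bigl\{\P(\sB\text{ outputs }1\text{ against }\sA^*),\ \P(\sA\text{ outputs }{-1}\text{ against }\sB^*)\bigr\}\ge 1-n^{-c},
\]
\item $\sA^*$ and $\sB^*$ run in time $n^{O(\log n)}$, and
\item $\sA^*$ and $\sB^*$ run in polynomial time if $K(n)=O(\log n)$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:intro} follows from Theorem~\ref{thm:owf}, which allows any failure probability $2^{-\ell}$ and has running time polynomial in $n$ and $(2+K/\ell)^{\ell}$. Item~(iii) answers the question for logarithmically many messages, where \cite{MPS} requires constantly many. Item~(ii) answers it for all protocols that resist time $n^{O(\log n)}$. It reduces the exponent in the running time from at least order $1/\varepsilon$ in \cite{BHT} to $O(\log(1/\varepsilon))$. For constant $\ell$, Theorem~\ref{thm:owf} contains the theorem of \cite{BHT}.

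We do not answer the question for protocols which have $\omega(\log n)$ messages and resist only polynomial time. Theorem~\ref{thm:complexity} shows that this is the exact limit of attacks which access the protocol by sampling honest messages and reading outcomes. The optimal number of such accesses is
\begin{equation}\label{eq:intro_complexity}
(2+K/\ell)^{\Theta(\ell)} .
\end{equation}
This is superpolynomial if $\ell=\Theta(\log n)$ and $K=\omega(\log n)$, and also if $K=n^{\Omega(1)}$ and $\ell=\omega(1)$. The lower bound does not exclude reductions that use an inverter in other ways.

We now describe the nested expectation. Let $x$ be a partial transcript, let $P(x,\cdot)$ be the law of its honest extension by one message, and let $s(x)=1$ if $\sA$ speaks next and $s(x)=-1$ otherwise. Let $\sigma$ be the outcome and let $\Lambda$ be of order $\ell$. Put $z=\Lambda\sigma$ on complete transcripts and
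\begin{equation}\label{eq:nested}
z(x)=s(x)\ln\sum_yP(x,y)e^{s(x)z(y)} .
\end{equation}
Since the speakers alternate, $v=e^{sz}$ satisfies $v(x)=\sum_yP(x,y)f(v(y))$ with $f(a)=1/a$. This is a nested expectation of the form studied in \cite{BJK}. Suppose that a cheater reweights its honest messages by $e^{s(x)z(y)}$. The transcript law with a cheating $\sA$ then has density $e^{\Lambda\sigma-z(\varnothing)}$ with respect to the transcript law with a cheating $\sB$. Hence one of the two cheaters, depending on the sign of $z(\varnothing)$, loses with probability at most $e^{-\Lambda}$.

We take three ideas from \cite{BJK}. The nested expectation is rewritten as an expected terminal value plus a sum of increments, and is approximated by an iteration whose length does not depend on $K$. The sum of increments is sampled at one random time index. The last iterate is a telescoping sum of corrections, and the recursion spends geometrically fewer samples on the later and more expensive ones.

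The error bounds of \cite{BJK} do not apply, because they need the Lipschitz constants of $a\mapsto f(a)-a$ to have a bounded sum over the $K$ steps. We use a bound on a quadratic variation instead. To keep it small, we raise $\Lambda$ in small steps and change the measure after each step, as Tevzadze \cite{Tev} does for quadratic backward stochastic differential equations. We also replace sample averages by Bernoulli factories (see \cite{KO,NP,Huber1,Huber2}, and cf.\ \cite{DHKN} for their use in sampling from exponential weights).

Recursions like \eqref{eq:nested} are familiar from entropy-regularized games (see, e.g., \cite{Grill}) and from series-parallel electrical networks (see, e.g., \cite{JK}). For other estimators of nested expectations we refer to \cite{SW,SWB,SHK}, where the depth is treated as a constant, and to \cite{BJKK,Grill}, where the problem is discounted.

The article proceeds in three steps. Section~\ref{sec:scheme} defines the iteration and the sampling scheme. Section~\ref{sec:error} bounds the probability that the attack fails. Section~\ref{sec:complexity} bounds its cost, proves the lower bound in \eqref{eq:intro_complexity}, and derives the consequences for one-way functions.

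\section{Multilevel Picard (MLP) type attacks on two-party games}
\label{sec:scheme}

Subsection~\ref{subsec:iteration} introduces games and the iteration which approximates \eqref{eq:nested}. Subsection~\ref{subsec:coins} provides three exact operations on random signs. Subsection~\ref{subsec:sampling} uses them to turn the iteration into an algorithm.

\subsection{Iteration scheme for the nested expectation}
\label{subsec:iteration}

\begin{setting}\label{setting}
Let $K\in\N$ and let $\Sigma$ be a nonempty finite set. A \emph{node} is a word $x$ over $\Sigma$ of length $|x|\le K$. It is a \emph{leaf} if $|x|=K$ and \emph{internal} otherwise. The children of an internal node are its extensions by one symbol. For every internal $x$ let $P(x,\cdot)$ be a probability distribution on its children and let $s(x)=(-1)^{|x|}$. Let $\sigma\colon\Sigma^K\to\{-1,1\}$.

We call $(P,\sigma)$ a \emph{game} between the parties $1$ and $-1$. Party $s(x)$ moves at $x$, it is \emph{honest} if it moves according to $P$, and party $\sigma(\omega)$ wins at the leaf $\omega$. For a kernel $Q$ we write $(Qf)(x)=\sum_yQ(x,y)f(y)$.

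Let $h=1/16$ and $Z_0=0$. For $j\in\N_0$ define recursively
\begin{align}
r_j(x)&=s(x)\ln\sum_yP(x,y)\,e^{s(x)(Z_j(y)-Z_j(x))},\label{eq:r}\\
P_j(x,y)&=P(x,y)\,e^{s(x)(Z_j(y)-Z_j(x)-r_j(x))}\label{eq:P}
\end{align}
for internal $x$, and
\begin{equation}\label{eq:w}
w_{j+1}(x)=\E^j_x\Bigl[h\,\sigma(X_K)+\sum_{t=|x|}^{K-1}r_j(X_t)\Bigr],\qquad Z_{j+1}(x)=Z_j(x)+w_{j+1}(x)
\end{equation}
for all nodes $x$. Here $\E^j_x$ refers to the Markov chain $(X_t)_{|x|\le t\le K}$ with $X_{|x|}=x$ and transition kernel $P_j$.
\end{setting}

By \eqref{eq:r}, each $P_j$ is a probability kernel, and $r_0=0$ and $P_0=P$. The function $r_j$ is the residual of $Z_j$ in \eqref{eq:nested}. The attack consists in moving according to $P_J$ for a suitable $J$.

\begin{lemma}\label{lem:identities}
Assume Setting~\ref{setting}, let $j\in\N_0$, let $x$ be internal, and write $w=w_{j+1}$ and $s=s(x)$. Then
\begin{enumerate}[(i)]
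\item $Z_j=jh\sigma$ on the leaves,
\item $w(x)=r_j(x)+(P_jw)(x)$,
\item $P_{j+1}(x,y)=P_j(x,y)e^{sw(y)}/(P_je^{sw})(x)$ for every child $y$ of $x$, and
\item $r_{j+1}(x)=s\ln\bigl((P_je^{sw})(x)\bigr)-(P_jw)(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:identities}]
Item~(i) follows from \eqref{eq:w} by induction, and item~(ii) is the Markov property. By \eqref{eq:P}, both sides of item~(iii) are probability distributions in $y$ which are proportional to $P(x,y)e^{sZ_{j+1}(y)}$. Finally, \eqref{eq:r} and \eqref{eq:P} give
\[
e^{sr_{j+1}(x)}=e^{sr_j(x)}\sum_yP_j(x,y)e^{s(w(y)-w(x))} .
\]
Taking logarithms and inserting item~(ii) yields item~(iv).
\end{proof}

\subsection{Exact operations on coins}
\label{subsec:coins}

A \emph{coin for $a\in[-1,1]$} is a procedure whose calls, or \emph{flips}, return independent signs with mean $a$. The operations below are known to exist (see \cite{KO,NP}). We include proofs to make the running times explicit. The first construction is a variant of those of Huber \cite{Huber1,Huber2}. We use that a bit with a given rational mean can be drawn from fair bits in expected time polynomial in the bit length of the mean.

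\begin{lemma}\label{lem:linear}
Let $C\in\{4/3,3/2\}$. There is an algorithm which, given independent bits with an unknown mean $p$ satisfying $Cp\le5/6$, returns a bit with mean $Cp$. Its expected running time is bounded by an absolute constant.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:linear}]
For $j\in\N$ let $\beta_j=1+2^{-j-3}$, $k_j=2^{j+6}$, $C_j=C\prod_{i<j}\beta_i$, and $y_j=C_jp$. Since $\prod_j\beta_j\le e^{1/8}$, we have $C_j\le2$ and $y_j\le19/20$.

The algorithm starts in stage $1$ with a counter $i=1$. In stage $j$ it repeats the following trial while $0<i<k_j$. With probability $1/(1+C_j)$ it increases $i$ by one. Otherwise it reads an input bit and decreases $i$ by one if that bit is $1$. If $i$ reaches $0$, it returns $1$. If $i$ reaches $k_j$, it enters stage $j+1$ with probability $\beta_j^{-k_j}$ and returns $0$ otherwise.

The counter has drift $(1-y_j)/(1+C_j)\ge1/60$, so stage $j$ has at most $60k_j$ trials in expectation. Moreover, $\beta_j^{-k_j}\le2^{-8}$, and this probability can be realized by $k_j$ bits with mean $1/\beta_j$. The expected running time is therefore at most $\sum_j2^{-8(j-1)}k_j\operatorname{poly}(j)<\infty$.

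In each trial a decrease is $y_j$ times as likely as an increase, so the trial preserves the expectation of $y_j^i$ (with $0^0=1$). Also $y_j^{k_j}=\beta_j^{-k_j}y_{j+1}^{k_j}$. Hence the process which equals $y_j^i$ before termination and the output afterwards is a martingale with values in $[0,1]$. By optional stopping, the output has mean $y_1=Cp$.
\end{proof}

\begin{lemma}\label{lem:coins}
There are an absolute constant $C_0\ge 2$ and algorithms $\Dbl$, $\Expo$, and $\Logo$ which turn a coin for an unknown $a\in[-1/4,1/4]$ into coins for $2a$, $e^a-1$, and $\ln(1+a)$, respectively. Each output flip takes at most $C_0$ input flips and at most $C_0$ further steps in expectation.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:coins}]
The indicator that a flip is $-1$ has mean $(1-a)/2\le5/8$. Apply Lemma~\ref{lem:linear} with $C=4/3$ and complement the result. This gives bits with mean $(1+2a)/3\le1/2$. Apply Lemma~\ref{lem:linear} to them with $C=3/2$. The result has mean $(1+2a)/2$ and defines $\Dbl$.

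Next let $c_1,c_2,\dots$ be rational numbers with $|c_k|\le2^{-k}$, computable in time polynomial in $k$. Draw $k\in\N$ with probability $2^{-k}$, and multiply $k$ flips of a coin for $a'$ by a sign with mean $2^kc_k$. This is a coin for $\sum_kc_k(a')^k$. With $a'=a$ and $c_k=1/(2\,k!)$ we get a coin for $(e^a-1)/2\in[-1/4,1/4]$, and doubling it gives $\Expo$. With $a'=2a$ and $c_k=(-1)^{k+1}/(k2^k)$ we get $\Logo$. The cost bounds follow from Wald's identity.
\end{proof}

\subsection{Recursive sampling scheme}
\label{subsec:sampling}

An \emph{oracle call} returns either a fresh sample from $P(x,\cdot)$ at a chosen internal node $x$, or the value of $\sigma$ at a chosen leaf. The \emph{cost} of an algorithm is the number of its oracle calls and elementary steps. Copying a node or handling an index counts as one step.

The procedure $\Move_j(x)$ below is meant to sample from $P_j(x,\cdot)$, while $\Res_j(x)$ and $\Cor_j(x)$ are meant to be coins for $r_j(x)$ and $w_j(x)$. This is verified in Proposition~\ref{prop:cost}.

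\begin{setting}\label{setting:scheme}
Assume Setting~\ref{setting}, let $b\in\N$, let $p=\lceil\log_2(b+1)\rceil$, and let $\beta(x)=\lceil(K-|x|)/b\rceil$. Define the following procedures for $j\in\N_0$. Every call uses fresh randomness.
\begin{enumerate}[(a)]
\item $\Move_0(x)$ is an oracle call at $x$, and $\Res_0(x)$ is a uniform sign.

\item For a leaf $x$, $\Cor_{j+1}(x)$ is a sign with mean $h\sigma(x)$. For internal $x$, let $u=K-b(\beta(x)-1)$ and consider the following coin. Draw $i$ uniformly from $\{|x|,\dots,|x|+2^p-1\}$. If $i>u$, return a uniform sign. Otherwise generate a path $X_{|x|}=x,\dots,X_i$ with $\Move_j$, and return $\Res_j(X_i)$ if $i<u$ and $\Cor_{j+1}(X_u)$ if $i=u$. Then $\Cor_{j+1}(x)$ is obtained by applying $\Dbl$ to this coin $p$ times.

\item $\Move_{j+1}(x)$ repeatedly draws $y=\Move_j(x)$ and flips $\Expo(s(x)\Cor_{j+1}(y))$. It returns the first $y$ for which the flip is $1$.

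\item Let $\mathsf U$ be the coin which draws $y=\Move_j(x)$ and flips $\Expo(s(x)\Cor_{j+1}(y))$. Let $\mathsf V$ be the coin which draws $y=\Move_j(x)$ and flips $\Cor_{j+1}(y)$. Then $\Res_{j+1}(x)$ is $\Dbl$ applied to the equal mixture of $s(x)\Logo(\mathsf U)$ and $-\mathsf V$.
\end{enumerate}
\end{setting}

The scheme never estimates $Z_j=w_1+\dots+w_j$ as a whole. Reweighting by $e^{\pm Z_j}$ in one step could cost a factor $e^{\Theta(j)}$ at level $j$ of the recursion. Reweighting by a single correction costs a constant factor.

\section{Error analysis for MLP type attacks}
\label{sec:error}

The goal of this section is Proposition~\ref{prop:error} in Subsection~\ref{subsec:full}, which bounds the failure probability of the attack. It rests on the residual bound of Lemma~\ref{lem:residual} in Subsection~\ref{subsec:residual}, which is uniform in $j$ and $K$. Both proofs use the discrete form of Khas'minskii's lemma \cite{Khas} recalled in Subsection~\ref{subsec:apriori}.

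\subsection{A priori estimates for additive functionals}
\label{subsec:apriori}

\begin{lemma}\label{lem:khas}
Assume Setting~\ref{setting}, let $j\in\N_0$, let $f$ be a nonnegative function on the internal nodes, and let $\rho>0$ satisfy $\E^j_x\sum_{t=|x|}^{K-1}f(X_t)\le\rho$ for all nodes $x$. Then for every node $x$, all $k\in\N$, and all $\lambda\in[0,1/\rho)$, the sum $S=\sum_{t=|x|}^{K-1}f(X_t)$ satisfies
\[
\E^j_x[S^k]\le k!\,\rho^k\qquad\text{and}\qquad\E^j_x[e^{\lambda S}]\le(1-\lambda\rho)^{-1}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:khas}]
We have $S^k\le k!\sum_{t_1\le\dots\le t_k}f(X_{t_1})\cdots f(X_{t_k})$. Given the path up to time $t_{k-1}$, the sum of $f(X_{t_k})$ over $t_k\ge t_{k-1}$ has expectation at most $\rho$. Repeating this for the other indices proves the first bound. Summing the exponential series proves the second.
\end{proof}

\subsection{Recursive estimates for the residuals}
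\label{subsec:residual}

\begin{lemma}\label{lem:residual}
Assume Setting~\ref{setting}. Then for all $j\in\N_0$ and all nodes $x$ it holds that
\begin{equation}\label{eq:invariant}
\E^j_x\sum_{t=|x|}^{K-1}|r_j(X_t)|\le h .
\end{equation}
In particular, $|r_j|\le1/16$ and $|w_{j+1}|\le1/8$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:residual}]
For each $j$, the last two bounds follow from \eqref{eq:invariant} and \eqref{eq:w}. We prove \eqref{eq:invariant} by induction. It holds for $j=0$ because $r_0=0$. Assume it for $j$, write $w=w_{j+1}$, and let $v(x)$ be the variance of $w$ under $P_j(x,\cdot)$.

We first bound the new residual and the change of kernel in terms of $v$. Fix an internal $x$ and let $D=s(x)(w(Y)-(P_jw)(x))$ with $Y\sim P_j(x,\cdot)$. Then $\E D=0$, $\E D^2=v(x)$, and $|D|\le1/4$. Item~(iv) of Lemma~\ref{lem:identities} says that $s(x)r_{j+1}(x)=\ln\E e^D$. Since $1\le\E e^D\le1+\E D^2$, we obtain
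\begin{equation}\label{eq:r_by_v}
|r_{j+1}(x)|\le v(x).
\end{equation}
By item~(iii) of Lemma~\ref{lem:identities}, $P_{j+1}(x,\cdot)$ has density $e^D/\E e^D$ with respect to $P_j(x,\cdot)$. Since $0\le D(e^D-1)\le2D^2$, the relative entropy satisfies
\begin{equation}\label{eq:KL_by_v}
\KL\bigl(P_{j+1}(x,\cdot)\,\|\,P_j(x,\cdot)\bigr)=\frac{\E[D(e^D-1)]}{\E e^D}-\ln\E e^D\le2v(x).
\end{equation}

Next we bound $V=\sum_{t=|x|}^{K-1}v(X_t)$ under the old kernel. By item~(ii) of Lemma~\ref{lem:identities}, the process $M_t=w(X_t)+\sum_{i=|x|}^{t-1}r_j(X_i)$ is a martingale under $\E^j_x$, and its increments have conditional variances $v(X_t)$. With $S=\sum_{t=|x|}^{K-1}|r_j(X_t)|$ we have $|M_K|\le h+S$. The induction hypothesis and Lemma~\ref{lem:khas} therefore give, for every $x$,
\[
\E^j_xV\le\E^j_x[M_K^2]\le h^2+2h\,\E^j_xS+\E^j_x[S^2]\le5h^2 .
\]
A second application of Lemma~\ref{lem:khas} shows that $\E^j_xe^{\lambda V}\le2$ for $\lambda=1/(10h^2)=25.6$.

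Finally we pass to the new kernel. For probability measures $\nu'$ and $\nu$ on a finite set and any function $F$, Jensen's inequality gives $\int F\,d\nu'\le\KL(\nu'\|\nu)+\ln\int e^Fd\nu$. Apply this to $F=\lambda V$ and the laws of the paths from $x$ under $P_{j+1}$ and $P_j$. The chain rule for relative entropy and \eqref{eq:KL_by_v} yield
\[
\lambda\,\E^{j+1}_xV\le2\,\E^{j+1}_xV+\ln2 .
\]
Thus $\E^{j+1}_xV\le(\ln2)/23.6\le h$. Together with \eqref{eq:r_by_v}, this is \eqref{eq:invariant} for $j+1$.
\end{proof}

\subsection{Full error analysis for MLP type attacks}
\label{subsec:full}

Lemma~\ref{lem:residual} bounds the residual only by a constant. This is enough, because the second moment of the attacker's likelihood ratio can be written as an expectation under $P_j$.

\begin{prop}\label{prop:error}
Assume Setting~\ref{setting}, let $\ell\in\N$ and $J=48\ell$, and let $\iota\in\{-1,1\}$ satisfy $\iota Z_J(\varnothing)\ge0$. Let $\mu$ be the law of the leaf when both parties are honest. Let $\mu^*$ be its law when party $\iota$ moves according to $P_J$ and the other party is honest. Then
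\begin{enumerate}[(i)]
\item $\mu^*(\sigma\ne\iota)\le2^{-\ell}$, and
\item $\int\varphi\,d\mu^*\le\bigl(2e^{3\ell}\int\varphi\,d\mu\bigr)^{1/2}$ for every $\varphi\colon\Sigma^K\to[0,1]$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:error}]
For a leaf $\omega$ let $\omega_t$ be its prefix of length $t$, and let $R(\omega)=\sum_{t<K}r_J(\omega_t)$. For $e\in\{-1,1\}$ put
\[
a_e(\omega)=\prod_{t<K:\ s(\omega_t)=e}\exp\Bigl(e\cdot\bigl(Z_J(\omega_{t+1})-Z_J(\omega_t)-r_J(\omega_t)\bigr)\Bigr).
\]
By \eqref{eq:P}, we have $\mu^*=a_\iota\mu$, and $\nu=a_1a_{-1}\mu$ is the law of $X_K$ under $\E^J_\varnothing$. The increments of $Z_J$ telescope and $Jh=3\ell$. Hence item~(i) of Lemma~\ref{lem:identities} gives
\[
a_\iota/a_{-\iota}=\exp\bigl(3\ell\iota\sigma-\iota Z_J(\varnothing)-\iota R\bigr).
\]
Lemma~\ref{lem:residual} and Lemma~\ref{lem:khas} now show that
\[
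\int a_\iota^2\exp(-3\ell\iota\sigma)\,d\mu=\int\exp\bigl(-\iota Z_J(\varnothing)-\iota R\bigr)\,d\nu\le\int\exp(|R|)\,d\nu\le\frac1{1-h}\le2 .
\]
Consequently,
\[
\int_{\{\sigma\ne\iota\}}a_\iota^2\,d\mu\le2\exp(-3\ell)\le4^{-\ell}\qquad\text{and}\qquad\int a_\iota^2\,d\mu\le2\exp(3\ell).
\]
Both items follow from the Cauchy--Schwarz inequality, using $\varphi^2\le\varphi$ for item~(ii).
\end{proof}

\section{Complexity analysis for attacks on coin-flipping protocols}
\label{sec:complexity}

Subsection~\ref{subsec:cost} shows that the scheme of Setting~\ref{setting:scheme} is exact and bounds its cost. Subsection~\ref{subsec:lower} constructs games on which no attack is substantially cheaper, which leads to Theorem~\ref{thm:complexity}. Subsection~\ref{subsec:owf} replaces the oracle by an inverter and proves Theorem~\ref{thm:owf}.

\subsection{Cost analysis for MLP type attacks}
\label{subsec:cost}

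\begin{prop}\label{prop:cost}
Assume Setting~\ref{setting:scheme}. Then, with an absolute constant $C$,
\begin{enumerate}[(i)]
\item $\Move_j(x)$ has law $P_j(x,\cdot)$, $\Res_j(x)$ is a coin for $r_j(x)$, and $\Cor_j(x)$ is a coin for $w_j(x)$, and
\item each of these procedures has expected cost at most $(b+1)^{C(2j+\lceil K/b\rceil+1)}$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:cost}]
Give $\Move_j(x)$ and $\Res_j(x)$ the rank $2j+\beta(x)$, and give $\Cor_j(x)$ the rank $2j-1+\beta(x)$. The function $\beta$ does not increase along paths. In part~(b) of Setting~\ref{setting:scheme} we have $1\le u-|x|\le b\le2^p-1$ and $\beta(X_u)=\beta(x)-1$. Hence every procedure calls only procedures of smaller rank, and we may argue by induction on the rank.

Item~(i) is clear for part~(a) and for leaves. In part~(b), the induction hypothesis and the Markov property show that the coin to be doubled has mean
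\[
2^{-p}\,\E^j_x\Bigl[\sum_{i=|x|}^{u-1}r_j(X_i)+w_{j+1}(X_u)\Bigr]=2^{-p}w_{j+1}(x).
\]
Lemma~\ref{lem:residual} gives $|w_{j+1}|\le1/8$, so Lemma~\ref{lem:coins} applies to all $p$ doublings.

In part~(c), a proposal $y\sim P_j(x,\cdot)$ is accepted with probability $\frac12e^{s(x)w_{j+1}(y)}\ge\frac13$. The output therefore has law $P_{j+1}(x,\cdot)$ by item~(iii) of Lemma~\ref{lem:identities}.

In part~(d), $\mathsf U$ is a coin for $(P_je^{s(x)w_{j+1}})(x)-1\in[-1/4,1/4]$, and $\mathsf V$ is a coin for $(P_jw_{j+1})(x)$. By item~(iv) of Lemma~\ref{lem:identities}, the mixture is a coin for $r_{j+1}(x)/2$. It may be doubled by Lemma~\ref{lem:residual}. This proves item~(i).

Parts~(c) and~(d) make $O(1)$ recursive calls and $O(1)$ other steps in expectation. In part~(b), the $p$ doublings need at most $C_0^p$ flips and $2C_0^p$ steps in expectation, and each flip makes at most $b+1$ recursive calls. Hence there is $D=(b+1)^{O(1)}$ which bounds, for every procedure, both the expected number of recursive calls and the expected cost outside these calls.

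Whether a call is made, and at which node, is decided before its own randomness is drawn. So if $c_k$ is the largest expected cost among procedures of rank at most $k$, and $c_{-1}=0$, then $c_k\le D(1+c_{k-1})$. It follows that $c_k\le(2D)^{k+1}$, which proves item~(ii).
\end{proof}

Take $b=\lceil K/\ell\rceil$ and $J=O(\ell)$. Then $b+1\le2+K/\ell$, $\lceil K/b\rceil\le\ell$, and $K\le(1+K/\ell)^\ell$. A party which uses $\Move_J$ for all of its moves therefore has, against any opponent, an expected total cost of at most
\begin{equation}\label{eq:total_cost}
(2+K/\ell)^{O(\ell)} .
\end{equation}

\subsection{Optimality of MLP type attacks}
\label{subsec:lower}

A \emph{$q$-call strategy} is a randomized algorithm which plays the role of one party, knows $K$ and $\Sigma$, and makes at most $q$ oracle calls in every execution. Its computation is otherwise unrestricted.

The hard games below consist of blocks. In each block one party, whose identity is hidden, drives a Wright--Fisher population (cf., e.g., \cite{Kingman}), and this population selects the party who drives the next block. The identity of the driver matters to an observer only when two ancestral lines collide.

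\begin{setting}\label{setting:lower}
Let $k,m,M,K\in\N$ with $m$ and $M$ even, let $N=m^2$ and $G=N^2$, and assume $K\ge1+2kG$. Let $\Sigma=\{1,\dots,M\}$ and $[N]=\{1,\dots,N\}$, and let every $P(x,\cdot)$ be uniform. Let $\xi\in\{-1,1\}$, and for every node $z$ let $F_z\colon[N]\to[N]$ and $I_z\in[N]$. All of these are uniformly distributed and independent.

For $i\in\{0,\dots,k\}$ call the nodes of length $1+2iG$ \emph{anchors of level $i$}. Every anchor has a \emph{type} $\theta\in\{-1,1\}$. The anchor $a\in\Sigma$ of level $0$ has type $\xi(-1)^a$. Let $y$ be an anchor of level $i+1$ below the anchor $x$ of level $i$, and let $y^{(u)}$ be the prefix of $y$ of length $|x|+u$. For $t\in\{1,\dots,G\}$ put
\[
g_t=\begin{cases}F_{y^{(2t)}}&\text{if }\theta(x)=1,\\ F_{y^{(2t-1)}}&\text{if }\theta(x)=-1,\end{cases}
\qquad\text{and let}\qquad\theta(y)=(-1)^{(g_1\circ\dots\circ g_G)(I_y)} .
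\]
The outcome $\sigma$ of a leaf is the type of its prefix of length $1+2kG$.

Call a realization \emph{regular} if, for every internal node and every $g\colon[N]\to[N]$, at least a fraction $(1-\frac1{2K})N^{-N}$ of its children $z$ satisfy $F_z=g$.
\end{setting}

Anchors have odd length, so each $g_t$ is selected by a move of party $\theta(x)$.

\begin{lemma}\label{lem:survival}
Assume Setting~\ref{setting:lower}, fix a regular realization, and start the game at an anchor of level $0$ with type $\iota$. If party $\iota$ is honest, then it wins with probability at least $4^{-k}/2$, whatever the other party does.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:survival}]
Suppose first that $g_1,\dots,g_G$ are independent and uniform. Two distinct points have distinct images under $g_1\circ\dots\circ g_G$ with probability $(1-1/N)^G\le e^{-N}$. The composition is therefore constant with probability at least $1-Ne^{-N}\ge1/2$. By symmetry its value is then uniform on $[N]$. Since $N$ is even, the composition is a constant of any prescribed parity with probability at least $1/4$.

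Now let the game be at an anchor of type $\iota$ and level less than $k$. The maps $g_t$ are selected by the honest party. By regularity, each of them takes each value with conditional probability at least $(1-\frac1{2K})N^{-N}$, given the past. So the next anchor has type $\iota$ with probability at least $\frac14(1-\frac1{2K})^G$. The claim follows because $(1-\frac1{2K})^{kG}\ge1/2$.
\end{proof}

\begin{lemma}\label{lem:simulation}
Assume Setting~\ref{setting:lower}, let $i<k$, and let $\mathsf D$ be an algorithm which queries types of level $i+1$. Then there is an algorithm $\mathsf D'$ which queries types of level $i$ such that, conditionally on any assignment of the types of level $i$,
\begin{enumerate}[(i)]
\item $\mathsf D'$ and $\mathsf D$ have the same output distribution, and
\item the expected number of queries of $\mathsf D'$ is at most $2/m$ times that of $\mathsf D$.
\end{enumerate}
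\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:simulation}]
We may assume that $\mathsf D$ never repeats a query. The algorithm $\mathsf D'$ runs $\mathsf D$ and draws the indices $I_y$ and the entries of the maps $F_z$ when they are first needed. To answer a query $y$ below the anchor $x$ of level $i$, it computes $n_G(y)=I_y$ and then $n_{t-1}(y)=g_t(n_t(y))$ for $t=G,\dots,1$. We show that it can usually do so without knowing $\theta(x)$.

Say that two queries $y$ and $y'$ below $x$ \emph{collide at step $t$} if
\[
y^{(2t-1)}=y'^{(2t-1)},\qquad y^{(2t)}\ne y'^{(2t)},\qquad\text{and}\qquad n_t(y)=n_t(y').
\]
Suppose that $y$ collides with no earlier query at step $t$. Then, for both values of $\theta(x)$, the entry needed at this step has been drawn before if and only if some earlier query $y'$ satisfies $y'^{(2t)}=y^{(2t)}$ and $n_t(y')=n_t(y)$. In that case $n_{t-1}(y)=n_{t-1}(y')$, and we say that $y$ \emph{merges} with $y'$. Otherwise $n_{t-1}(y)$ is a fresh uniform index.

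Let $\mathsf D'$ query $\theta(x)$ at the first collision below $x$ or at the $(m+1)$st query below $x$, whichever comes first. Before that moment it uses the rule just described, and afterwards it uses the true value of $\theta(x)$. This simulation is exact, which proves item~(i).

Consider the $j$th query $y$ below $x$, where $j\le m$, and condition on a past without collisions below $x$. If $y$ merges with $y''$ at some step, then the two have the same prefixes and indices at that step and at all remaining steps. A collision of $y$ at one of these steps would also be a collision between $y''$ and another earlier query, which is excluded. Up to a merger, the indices $n_t(y)$ agree with independent uniform indices $U_t$ drawn in advance. For each earlier query $y'$, the two conditions on prefixes hold for at most one $t$, and $U_t=n_t(y')$ has probability $1/N$. Thus $y$ causes a collision with conditional probability at most $(j-1)/N\le1/m$.

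Let $q_x$ be the number of queries below $x$. Then $\mathsf D'$ queries $\theta(x)$ with probability at most $\E[q_x]/m+\P(q_x>m)\le2\E[q_x]/m$. Summing over $x$ proves item~(ii).
\end{proof}

\begin{prop}\label{prop:lower}
Assume Setting~\ref{setting:lower}, let $M$ be sufficiently large in terms of $K$ and $N$, and let $q\le\frac12(m/2)^k$. Then for every pair of $q$-call strategies, one for each party, there is a realization in which each of them loses against the honest opponent with probability at least $4^{-k-2}$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
There are at most $KM^KN^N$ pairs of an internal node and a map. By Hoeffding's inequality, each pair violates regularity with probability exponentially small in $M$. So for large $M$ the realization is regular with probability at least $7/8$.

An honest first move has type $1$ with probability $1/2$. By Lemma~\ref{lem:survival}, in every regular realization every strategy of party $-1$ loses with probability at least $4^{-k}/4$.

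Let $\mathsf D$ be the part of the strategy of party $1$ which produces the first move. It queries at most $q$ types of level $k$. Applying Lemma~\ref{lem:simulation} $k$ times gives an algorithm whose output has the same joint law with $\xi$ and which queries at most $q(2/m)^k\le1/2$ types of level $0$ in expectation. With probability at least $1/2$ it makes no query. This event, and the output on it, depend only on the internal randomness of the algorithm. Hence the first move has type $-1$ with probability at least $1/4$.

With probability at least $1/8$ the first move has type $-1$ and the realization is regular. So there is a regular realization in which the first move has type $-1$ with probability at least $1/8$. By Lemma~\ref{lem:survival}, party $1$ then loses with probability at least $4^{-k}/16$.
\end{proof}

These games can be made exactly fair. Let the first message carry an additional uniform sign, on which nothing else depends, and multiply the outcome by it. The proofs remain valid, since the proof of Lemma~\ref{lem:survival} allows either parity to be prescribed in the last block.

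\begin{theorem}\label{thm:complexity}
For $K,\ell\in\N$ let $\fQ(K,\ell)$ be the least $q$ with the following property: for every $\Sigma$ there is a pair of $q$-call strategies, one for each party, such that in every game with $K$ moves over $\Sigma$ at least one of them wins against the honest opponent with probability at least $1-2^{-\ell}$. Then there is an absolute constant $C$ such that for all $K\ge1$ and $\ell\ge12$,
\[
(2+K/\ell)^{\ell/128}\le\fQ(K,\ell)\le(2+K/\ell)^{C\ell}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:complexity}]
For the upper bound, let both strategies use $\Move_{48(\ell+1)}$ with $b=\lceil K/\ell\rceil$. Once the cost exceeds $2^{\ell+1}$ times the bound \eqref{eq:total_cost}, let them move arbitrarily. By Markov's inequality this happens with probability at most $2^{-\ell-1}$. By Propositions~\ref{prop:error} and~\ref{prop:cost}, one of the two strategies loses with probability at most $2^{-\ell-1}+2^{-\ell-1}$.

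For the lower bound, assume first that $K/\ell\ge2^{16}$. Let $k=\lfloor(\ell-5)/2\rfloor\ge\ell/4$, and let $m$ be the largest even integer with $m^4\le K/\ell$. Then $1+2km^4\le K$, $4^{-k-2}>2^{-\ell}$, and $m/2\ge\frac14(K/\ell)^{1/4}\ge(K/\ell)^{1/8}$. Proposition~\ref{prop:lower} gives
\[
\fQ(K,\ell)\ge\tfrac12(K/\ell)^{\ell/32}\ge(K/\ell)^{\ell/64}\ge(2+K/\ell)^{\ell/128}.
\]

Now assume that $K/\ell<2^{16}$. Take uniform moves over $2^{\ell-1}$ symbols, and let $\sigma=1$ exactly if the first move equals a hidden symbol. Every strategy of party $-1$ loses with probability $2^{1-\ell}>2^{-\ell}$. If the hidden symbol is uniform, a $q$-call strategy of party $1$ wins with probability at most $(q+1)2^{1-\ell}$. Hence $\fQ(K,\ell)\ge2^{\ell-2}\ge2^{17\ell/128}\ge(2+K/\ell)^{\ell/128}$.
\end{proof}

\subsection{One-way functions from coin-flipping protocols}
\label{subsec:owf}

All algorithms in this subsection are uniform, and PPT stands for probabilistic polynomial time. An \emph{efficient family} is a sequence of functions $f_\kappa$, $\kappa\in\N$, on bit strings of polynomially bounded length, where this length and the function values are computable in time polynomial in $\kappa$. It is a \emph{one-way function} if every PPT algorithm, given $1^\kappa$ and $f_\kappa(U)$ for a uniform input $U$, finds a preimage with probability $\kappa^{-\omega(1)}$.

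We use one external result. It is the reduction of Impagliazzo and Luby \cite{IL} from distributional inversion to inversion (see also \cite{Imp}), combined with Yao's amplification \cite{Yao}. Both reductions treat each value of $\kappa$ separately, and we state the result in that form.

\begin{prop}[\cite{IL,Imp,Yao}]\label{prop:IL}
For every efficient family $(f_\kappa)$ there is an efficient family $(g_\kappa)$ with the following property. For every PPT algorithm $\mathsf I$ and every $d\in\N$ there is a PPT algorithm $\mathsf J$ such that, for all sufficiently large $\kappa$ for which $\mathsf I$ inverts $g_\kappa$ with probability at least $\kappa^{-d}$, the laws of
\[
(U,f_\kappa(U))\qquad\text{and}\qquad\bigl(\mathsf J(1^\kappa,f_\kappa(U)),f_\kappa(U)\bigr)
\]
have total variation distance at most $1/\kappa$.
\end{prop}

\begin{setting}\label{setting:protocol}
Let $\sA$ and $\sB$ be PPT interactive algorithms which, on the common input $1^n$, exchange $K=K(n)$ messages and then output the same element of $\{-1,1\}$. We use the usual conventions that $K$ is computable in polynomial time, that the parties alternate with $\sA$ first, and that all messages are padded to lie in a set $\Sigma=\{0,1\}^{\operatorname{poly}(n)}$.

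Let $T\colon\N\to\N\setminus\{1\}$ be strictly increasing and let $\ell\colon\N\to\N$. Assume that both are computable in time $T(n)^{O(1)}$ and that
\[
T(n+1)\le T(n)^{O(1)}\qquad\text{and}\qquad\bigl(2+K(n)/\ell(n)\bigr)^{\ell(n)}\le T(n)^{O(1)} .
\]

The \emph{extended transcript} of an honest execution is the word in $\Sigma^{K+1}$ formed by the $K$ messages and one of two fixed symbols which encode the output. Let $\pi$ be its law, and let $X_t$ denote the prefix of length $t$. Call a word \emph{valid} if it occurs as a prefix with positive probability. For valid $x$ with $|x|\le K$, let $P^\circ(x,\cdot)$ be the conditional law of $X_{|x|+1}$ given $X_{|x|}=x$.
\end{setting}

\begin{lemma}\label{lem:sampler}
Assume Setting~\ref{setting:protocol}, let $c\in\N$, and assume that one-way functions do not exist. Then there is a probabilistic algorithm with running time $T(n)^{O(1)}$ which, given $1^n$ and any word $x$ with $|x|\le K$, extends $x$ by one symbol, and whose output law $P(x,\cdot)$ satisfies, for infinitely many $n$,
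\begin{equation}\label{eq:sampler}
\max_{0\le t\le K}\int\bigl\|P(X_t,\cdot)-P^\circ(X_t,\cdot)\bigr\|_{\mathrm{TV}}\,d\pi\le T(n)^{-c}.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:sampler}]
Since $T(n)>n$, there is $c'\in\N$ such that $\kappa_n=T(n)^{c'}\ge2(K+1)T(n)^c$ for all $n$. Let $f_{\kappa_n}$ take as input the coins of $\sA$ and $\sB$ for the parameter $n$ and a number $t'$ with $\lceil\log_2(K+1)\rceil$ bits. Let it return $(t,X_t)$, where $t=\min\{t',K\}$. Let $f_\kappa$ be constant for all other $\kappa$. This is an efficient family. Let $(g_\kappa)$ be as in Proposition~\ref{prop:IL}.

The family given by $\tilde g_\kappa=g_{\kappa_n}$ for $\kappa_n\le\kappa<\kappa_{n+1}$ is efficient and, by assumption, not one-way. So some PPT algorithm inverts it with inverse-polynomial probability for infinitely many $\kappa$. To invert $g_{\kappa_n}$, run this algorithm for every $\kappa\in[\kappa_n,\kappa_{n+1})$ and check the answers. Because $\kappa_{n+1}\le\kappa_n^{O(1)}$, this takes polynomial time and succeeds with inverse-polynomial probability for infinitely many $n$. Let $\mathsf J$ be the algorithm provided by Proposition~\ref{prop:IL}.

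Given $x$, apply $\mathsf J$ to $(|x|,x)$, run the protocol on the returned coins, and append to $x$ the $(|x|+1)$st symbol of the resulting extended transcript. If $\mathsf J$ fails, append a fixed symbol. A uniformly random preimage would give exactly $P^\circ(x,\cdot)$. Each value of $t$ has probability at least $1/(2K+2)$. Hence, for infinitely many $n$, the left side of \eqref{eq:sampler} is at most $2(K+1)/\kappa_n\le T(n)^{-c}$.
\end{proof}

The sampler is accurate only on typical honest transcripts, whereas our scheme may call it on very atypical ones. We therefore regard the sampler as the exact kernel of a different game and attack that game. Only the transcript that is actually played has to be compared with the real protocol, and item~(ii) of Proposition~\ref{prop:error} controls this transcript.

\begin{theorem}\label{thm:owf}
Assume Setting~\ref{setting:protocol} and assume that one-way functions do not exist. Then there exist probabilistic interactive algorithms $\sA^*$ and $\sB^*$ with running time $T(n)^{O(1)}$ such that for infinitely many $n$,
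\[
\max\bigl\{\P(\sB\text{ outputs }1\text{ against }\sA^*),\ \P(\sA\text{ outputs }{-1}\text{ against }\sB^*)\bigr\}\ge1-2^{-\ell(n)} .
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:owf}]
Write $\ell=\ell(n)$. Since $K$ and $2^\ell$ are at most $T(n)^{O(1)}$, there is $c\in\N$ such that $\gamma=T(n)^{-c}$ satisfies, for all $n$,
\begin{equation}\label{eq:gamma}
(K+2)\bigl(2e^{3(\ell+2)}(K+2)\gamma\bigr)^{1/2}\le2^{-\ell-2}.
\end{equation}
Let $P$ be the kernel of Lemma~\ref{lem:sampler}. For $\omega\in\Sigma^{K+1}$ let $\sigma(\omega)=1$ if the last symbol encodes $1$, and let $\sigma(\omega)=-1$ otherwise. Then $(P,\sigma)$ is a game with $K+1$ moves.

Let $\sA^*$ and $\sB^*$ choose their messages with $\Move_{48(\ell+2)}$ for this game, where $b=\lceil(K+1)/\ell\rceil$. Each oracle call and each step takes time $T(n)^{O(1)}$. By \eqref{eq:total_cost}, the expected running time is at most $T(n)^{O(1)}$. Stopping the attackers after $2^{\ell+1}$ times this bound makes the time bound strict and adds at most $2^{-\ell-1}$ to the failure probability. It remains to show that, without stopping, one of them fails with probability at most $2^{-\ell-1}$ whenever \eqref{eq:sampler} holds.

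Fix such an $n$. Let $\iota$, $\mu$, and $\mu^*$ be as in Proposition~\ref{prop:error} for the game $(P,\sigma)$, with $\ell+2$ in place of $\ell$. Define
\[
\eta(x)=\begin{cases}
\|P(x,\cdot)-P^\circ(x,\cdot)\|_{\mathrm{TV}}&\text{if $x$ is valid and }|x|\le K,\\
0&\text{if $x$ is valid and }|x|=K+1,\\
1&\text{if $x$ is not valid.}
\end{cases}
\]
Coupling $\pi$ and $\mu$ one symbol at a time and using \eqref{eq:sampler} gives $\|\pi-\mu\|_{\mathrm{TV}}\le(K+1)\gamma$. Hence $\int\eta(X_t)\,d\mu\le(K+2)\gamma$ for every $t\le K+1$. Item~(ii) of Proposition~\ref{prop:error} and \eqref{eq:gamma} then yield
\begin{equation}\label{eq:eta}
\sum_{t=0}^{K+1}\int\eta(X_t)\,d\mu^*\le2^{-\ell-2}.
\end{equation}

Consider the real execution between the attacker of party $\iota$ and the honest algorithm of the other party. The attacker's messages depend only on the transcript and on fresh randomness. So, given a valid partial transcript $x$, the coins of the honest party are uniform among those consistent with $x$, just as in an honest execution. If the honest party speaks at $x$, the next transcript therefore has law $P^\circ(x,\cdot)$.

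We couple this execution with a path $(X_t)$ of law $\mu^*$. As long as the two agree, the attacker sends the same message in both. At a move of the honest party they can be made to separate with conditional probability at most $\eta(X_t)$. By \eqref{eq:eta} and item~(i) of Proposition~\ref{prop:error}, with probability at least $1-2^{-\ell-1}$ the real transcript equals $X_K$, the word $X_{K+1}$ is valid, and $\sigma(X_{K+1})=\iota$.

On this event the honest party outputs $\iota$. Indeed, the pairs of coins consistent with $X_K$ form a nonempty product set. On this set the two outputs agree, and each depends on only one factor, so both are constant. Their value is the one encoded by the last symbol of the only valid extension of $X_K$, which is $X_{K+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
Apply Theorem~\ref{thm:owf} with $\ell(n)=c\lceil\log_2(n+1)\rceil$. If $K(n)=O(\log n)$, then $K/\ell$ is bounded and we may take $T(n)=n+1$. In general $K$ is polynomially bounded, and we may take $T(n)=n+2^{\lceil\log_2(n+1)\rceil^2}$.
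\end{proof}

\end{document}
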